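\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Bun}{Bun}
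\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Hyperbolicity for very stable bundles]{Hyperbolicity and the
Shafarevich problem for very stable bundles on complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $G$-bundle on a complex projective curve of genus $g>1$ is very
stable if it has no non-zero nilpotent Higgs fields. We prove that for
every simple group $G$ the moduli stack of very stable $G$-bundles is
hyperbolic: holomorphic families satisfy a Schwarz lemma, and the base
of an algebraic family of maximal variation is of log general type. In
particular, in every rank and degree, the complement of the wobbly
locus is hyperbolically embedded in the moduli space of vector bundles
with fixed determinant. This proves the logarithmic
Green--Griffiths--Lang conjecture for this complement, with empty
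exceptional set. Furthermore, we show that a given algebraic curve
admits only finitely many non-constant maps to it. The main tool is the
Lang--N\'eron theorem for the generic Hitchin fiber.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Shafarevich problem over function fields asks whether a given
curve carries only finitely many non-isotrivial families of objects of
a given kind without degenerate members. For families of curves it was
solved by Parshin and Arakelov \cite{Pa,Ar}. It is one aspect of the
hyperbolicity of a moduli space. The conjectures of Green--Griffiths,
Lang, and Vojta \cite{GG,La,Vo} predict that a quasi-projective variety
all of whose subvarieties are of log general type contains no entire
curves, and that the degree of an algebraic curve in it is bounded in
terms of its Euler characteristic. For the moduli of canonically
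polarized manifolds, hyperbolicity theorems were obtained in
\cite{VZ,TY,CP}.

The moduli spaces of $G$-bundles on a curve are covered by rational
curves, so nothing of this kind holds if ``degenerate'' means
unstable. There is, however, a finer notion, due to Drinfeld and
Laumon \cite{Lau}: that of a \emph{very stable} bundle. It singles out
the open set on which sheaves with nilpotent singular support, such as
Hecke eigensheaves, are local systems.

In this paper we prove that this open set is hyperbolic, in both the
analytic and the birational sense, for every simple group and every
curve of genus $g>1$. For vector bundles we also solve the
corresponding Shafarevich problem.

\subsection{Main objects} \label{objects}

Let $X$ be a connected smooth projective curve over $\C$ of genus
$g>1$, $K$ its canonical bundle, and $G$ a connected simple algebraic
group. Put $n=(g-1)\dim G$. For a $G$-bundle $E$ on $X$ we have the
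dual vector spaces
$$
T_E=H^1(X,\ad E), \qquad T^*_E=H^0(X,\ad E\otimes K).
$$
The elements of $T^*_E$ are the \emph{Higgs fields} on $E$. Homogeneous
generators of the ring of invariant polynomials on the Lie algebra, of
degrees $d_i\geq 2$, define the \emph{Hitchin map} \cite{Hi}
$$
h_E: T^*_E\to \cB:=\bigoplus_i H^0(X,K^{d_i}), \qquad \dim\cB=n .
$$
We let $t\in\C^\times$ act on $\cB$ by $t\cdot(b_i)=(t^{d_i}b_i)$, so
that $h_E$ is equivariant.

The bundle $E$ is \emph{very stable} if $h_E^{-1}(0)=\{0\}$. In this
case $h_E$ is finite, by homogeneity (see also \cite{PPN,HH}). The
Riemann--Roch theorem then shows that $H^0(X,\ad E)=0$ and
$\dim T^*_E=n$. Very stable bundles are stable, and they form a dense
open substack
$$
\cU\subset\Bun_G
$$
of the moduli stack of $G$-bundles \cite{Lau,Fa,BR}. It is a smooth
Deligne--Mumford stack of finite type. By a holomorphic
(resp.\ algebraic) \emph{family} over $S$ we mean a holomorphic
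(resp.\ algebraic) map $f:S\to\cU$. Its differential $df$ is the
Kodaira--Spencer map.

Let $M$ be the moduli space of semistable $G$-bundles \cite{Ra}. We fix
a projective embedding of $M$ and write $\norm{\cdot}_M$ for the
Fubini--Study length. A family $f$ defines a map $f_M:S\to M$.

Following Donagi and Pantev \cite{DP1}, semistable bundles that are not
very stable are called \emph{wobbly}. Pal and Pauly \cite{PP} described
the wobbly divisors in rank two and computed their classes. In rank two
and genus two their geometry is worked out in \cite{DPS}, and
Bhattacharya and Matsubara \cite{BM} study the fundamental group of the
complement for intersections of two quadrics. Already in genus two the
wobbly divisor does not have normal crossings. The results below do not
use any description of its components or singularities. We are not
aware of earlier work that poses or answers the hyperbolicity question
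for $\cU$.

\subsection{The Hitchin norm}

Fix norms on the spaces $H^0(X,K^{d_i})$ and put
$|b|=\max_i\norm{b_i}^{1/d_i}$ for $b\in\cB$.

\begin{definition}
Let $E$ be very stable. The \emph{Hitchin norm} of $\xi\in T_E$ is
$$
\norm{\xi}_H:=\max\{\,|\langle\phi,\xi\rangle| \;:\; \phi\in T^*_E,\
|h_E(\phi)|\leq 1\,\}.
$$
\end{definition}

This is a norm, because the maximum is taken over a compact
neighborhood of zero. Our first result is a Schwarz lemma for it.

\begin{theorem} \label{schwarz}
There is a constant $C$ such that every holomorphic family $f$ of very
stable $G$-bundles over the unit disc satisfies $\norm{f'(0)}_H\leq C$.
\end{theorem}

The Hitchin norm dominates a multiple of $\norm{\cdot}_M$ (Lemma
\ref{compare}). This gives the following consequences.

\begin{corollary} \label{cons}
There is a constant $C'$ such that the following holds for every
holomorphic family $f$ of very stable $G$-bundles over a connected
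Riemann surface $S$.
\begin{enumerate}
\item If $S$ is the unit disc, then $\norm{f_M'(0)}_M\leq C'$.
\item If $S$ is the punctured disc, then $f_M$ extends holomorphically
across the puncture.
\item Let $S=\ol S\setminus\Sigma$, where $\ol S$ is compact of genus
$q$ and $\Sigma$ is finite. If $2q-2+|\Sigma|\leq 0$, then $df=0$.
Otherwise $f_M$ extends to a morphism $\ol S\to M$ of degree at most
$C'(2q-2+|\Sigma|)$.
\end{enumerate}
\end{corollary}

\subsection{Families of maximal variation}

An algebraic family over a smooth connected variety has \emph{maximal
variation} if $df$ is injective at a general point. The following is
the analogue of Viehweg's hyperbolicity conjecture for very stable
bundles.

\begin{theorem} \label{gentype}
A smooth connected quasi-projective variety that carries a family of
very stable $G$-bundles of maximal variation is of log general type.
\end{theorem}

\subsection{The case of vector bundles}

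Let $r\geq 2$ and let $L$ be a line bundle on $X$ of any degree. Denote
by $M(r,L)$ the moduli space of semistable vector bundles of rank $r$
and determinant $L$, and by $U(r,L)$ the open set of very stable ones.
It is a smooth variety, and projectivization defines an \'etale map
from $U(r,L)$ to the stack $\cU$ for $G=PGL_r$.

\begin{theorem} \label{vect}
\hfill
\begin{enumerate}
\item $U(r,L)$ is hyperbolically embedded in $M(r,L)$. In particular,
it is Kobayashi hyperbolic and contains no entire curves.
\item Every irreducible closed subvariety of $U(r,L)$ is of log general
type.
\item For every smooth connected algebraic curve $S$ there are only
finitely many non-constant holomorphic maps $S\to U(r,L)$.
\end{enumerate}
\end{theorem}

Hyperbolic embedding means that the infinitesimal Kobayashi metric of
$U(r,L)$ is bounded below by a positive multiple of the Fubini--Study
metric, see \cite{Ko}, Sect.~3.3.

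\begin{remark}
The constants $C$ and $C'$ depend on $X$, $G$, and the choices made
above, and our proof does not compute them. We prove the finiteness
statement only for vector bundles, and we do not treat its analogue
over number fields.\qed
\end{remark}

All three theorems rest on the same observation. The cotangent fibers
$T^*_E$, $E\in\cU$, are algebraic Lagrangian multisections of the
Hitchin fibration. When $E$ moves in the direction $\xi$, the
multisection moves by the Hamiltonian flow of $\langle\phi,\xi\rangle$,
which is a multivalued algebraic function on $\cB$. If the branching of
this function did not move with $E$, we would obtain a continuous
family of algebraic sections of a fixed abelian scheme. The
Lang--N\'eron theorem forbids this.

The multivalued one-forms that appear here are the spectral data in the
program of Donagi and Pantev \cite{DP1}. Multivalued one-forms and
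their ramification were applied to hyperbolicity, in the setting of
representations of fundamental groups, by Zuo \cite{Zu}, Yamanoi
\cite{Ya}, and Cadorel--Deng--Yamanoi \cite{CDY}; our construction of
pluricanonical forms in Section \ref{pfgentype} follows that method.
The rescaling in Section \ref{pfschwarz} is Brody's \cite{Br}, and we
combine it with Liouville's theorem as Green did for complex tori
\cite{Gr}.

\subsection{The structure of the paper}

In Section \ref{abelian} we look at the group $GL_1$, for which the
theorems fail in an instructive way. In Section \ref{generalities} we
relate the motion of a very stable bundle to sections of the Hitchin
abelian scheme and prove two rigidity statements. Section \ref{general}
contains the proofs of Theorem \ref{schwarz}, Corollary \ref{cons}, and
Theorem \ref{gentype}, followed by the monodromy computation on which
they depend. Theorem \ref{vect} is proved in Section \ref{PGL}.

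\section{The abelian case} \label{abelian}

Let $G=GL_1$, and let $J$ be the Jacobian of $X$. Every line bundle is
very stable. We have
$$
\cB=H^0(X,K), \qquad T^*J=J\times\cB,
$$
and $h_E$ is the identity. The Hitchin norm is invariant under
translations. For $\xi\in\Lie J=\cB^*$, the entire curve
$f(s)=\exp(s\xi)$ has constant speed, so there is no Schwarz lemma.

Let us describe this curve in terms of the fibration $T^*J\to\cB$. The
cotangent fiber over $f(s)$ is a section of it. It is obtained from the
cotangent fiber over $f(0)$ by the time $s$ flow of the Hamiltonian
$$
\la(b)=\langle b,\xi\rangle .
$$
Thus $\la$ is a non-zero algebraic function of weight one, and the
section $\exp(s\,d\la)$ of the abelian scheme $J\times\cB$ is algebraic
for every $s$.

For a simple group there are no polynomials of weight one on $\cB$, but
there are many algebraic functions of weight one. We will show that a
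failure of Theorem \ref{schwarz} produces such a function whose flow is
algebraic for all times, exactly as above. We will also show that no
such function exists. Nothing in this section is used in the proofs.

\section{Generalities on Lagrangian multisections} \label{generalities}

Passing from a $G$-bundle to the associated bundle for the adjoint
group does not change $T_E$, $T^*_E$, or $h_E$. Hence in the proofs of
Theorems \ref{schwarz} and \ref{gentype} we may assume that \emph{$G$
is adjoint}, and we do so from now on, except in Section \ref{pfcons}.
We also replace $\Bun_G$ by one of its finitely many connected
components. We fix a surjective \'etale map $R\to\cU$ from a smooth,
possibly disconnected, variety.

\subsection{The spectral polynomial}

The Hitchin map $T^*R\to R\times\cB$ is $\C^\times$-equivariant, and
the preimage of $R\times\{0\}$ is the zero section. So it is finite. It
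is flat because both varieties are smooth of the same dimension. Let
$\mu$ be its degree. For $\xi\in T_E$ put
\begin{equation} \label{chi}
\chi(\xi,b;z):=\prod_{\phi\in h_E^{-1}(b)}
\bigl(z-\langle\phi,\xi\rangle\bigr)
=z^\mu+\sum_{j=1}^\mu c_j(\xi,b)\,z^{\mu-j},
\end{equation}
where the points of the fiber are counted with multiplicity. This is
the characteristic polynomial of a regular function on a finite flat
cover, so the $c_j$ are regular functions on $TR\times\cB$. The
function $c_j$ is homogeneous of degree $j$ in $\xi$ and of weight $j$
in $b$. In particular,
\begin{equation} \label{homog}
\chi(\xi,t\cdot b;tz)=t^\mu\chi(\xi,b;z).
\end{equation}
As polynomials in $(b,z)$, the $\chi(\xi,\cdot\,;\cdot)$ therefore lie
in a fixed finite-dimensional affine space. By definition,
\begin{equation} \label{normchi}
\norm{\xi}_H=\max\{\,|z| \;:\; \chi(\xi,b;z)=0,\ |b|\leq 1\,\}.
\end{equation}
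The right hand side is a continuous and proper function on that affine
space. In particular, the Hitchin norm is continuous on $TR$.

Let $\Eu$ be the vector field generating the $\C^\times$-action on
$\cB$. Suppose that $\la(b)$ is a local holomorphic root of a monic
polynomial satisfying \eqref{homog}. For $t$ near $1$, the number
$t^{-1}\la(t\cdot b)$ is a root over the point $b$, so it does not
depend on $t$. Hence
\begin{equation} \label{euler}
\Eu\la=\la .
\end{equation}

\subsection{Albanese sums}

The cotangent stack of $\Bun_G$ is the stack of pairs $(E,\phi)$. It
carries the Liouville form $\theta$ and the Hitchin map $h$ to $\cB$.
Let $\ft$ be a Cartan subalgebra and $W$ the Weyl group. A point
$b\in\cB$ is a section of $(\ft\otimes K)/W$, and its preimage
$\wt X_b$ in the total space of $\ft\otimes K$ is the \emph{cameral
curve}. We use the following standard description of the general fibers
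of $h$, see \cite{Hi,Fa,DG}, \cite{DP2}, Sects.~3--4, and \cite{Ngo},
Sect.~4.

\begin{theorem} \label{hitchin}
There is a dense Zariski open set $\cB^\circ\subset\cB$ over which the
cameral curves are smooth and the following holds.
\begin{enumerate}
\item $\cH:=h^{-1}(\cB^\circ)$ is a smooth variety, the form
$\omega=d\theta$ on it is symplectic, and the fibers $\cH_b$ are
Lagrangian.
\item $\cH$ is a torsor under a projective abelian scheme
$\cP\to\cB^\circ$.
\item The local system $H_1(\cP_b,\Q)$ is isomorphic to
$(H^1(\wt X_b,\Q)\otimes\ft_\Q)^W$.
\end{enumerate}
\end{theorem}

A holomorphic vector field on $\cH_b$ is invariant under translations.
So there is an isomorphism $\iota:T^*_b\cB\to\Lie\cP_b$, determined by
$$
\omega(w,\iota\alpha)=\alpha(dh(w))
$$
for all tangent vectors $w$ to $\cH$ at points of $\cH_b$.

Let $f$ be a holomorphic family over a disc $\DD$ centered at $0$, with
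coordinate $s$. Put
$$
\Lambda:=\{(s,\phi): s\in\DD,\ \phi\in T^*_{f(s)}\}, \qquad
\ell(s,\phi):=\langle\phi,f'(s)\rangle .
$$
The manifold $\Lambda$ is finite and flat of degree $\mu$ over
$\DD\times\cB$, and the characteristic polynomial of $\ell$ is
$$
\chi_f(s,b;z):=\chi(f'(s),b;z).
$$
Over $\cB^\circ$ we have a holomorphic map $u$ from $\Lambda$ to $\cH$.

\begin{lemma} \label{flow}
Wherever $\Lambda\to\DD\times\cB^\circ$ is \'etale, we have
$\pa_su=\iota(d_b\ell)$ in the local coordinates $(s,b)$.
\end{lemma}

\begin{proof}
By the definition of the Liouville form, $u^*\theta=\ell\,ds$. Hence
$u^*\omega=d_b\ell\wedge ds$, that is,
$\omega(\pa_vu,\pa_su)=\pa_v\ell$ for every $v\in T_b\cB$. The vector
$\pa_su$ is tangent to $\cH_b$, and $dh(\pa_vu)=v$.
\end{proof}

\begin{definition}
Let $O\subset\cB^\circ$ be an open ball and $\sigma$ a holomorphic
section of $\cP$ over $O$. We call $\sigma$ an \emph{Albanese sum of
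length $m$} if there are very stable bundles $E,E'$ such that for every
$b\in O$
\begin{equation} \label{alb}
\sigma(b)=\sum_{j=1}^m\bigl((E,\phi_j)-(E',\phi'_j)\bigr)
\end{equation}
for some $\phi_j\in h_E^{-1}(b)$ and $\phi'_j\in h_{E'}^{-1}(b)$. We
call $\sigma$ \emph{algebraic} if its image lies in an $n$-dimensional
algebraic subvariety of $\cP$.
\end{definition}

\begin{lemma} \label{trace}
Let $\Lambda'$ be an open and closed subset of $\Lambda|_{\DD\times
O}$, of degree $m$ over $\DD\times O$, and let $\Tr\ell$ be the trace
of $\ell|_{\Lambda'}$. Then for every $s\in\DD$ the section
$$
\exp\iota\Bigl(d_b\int_0^s\Tr\ell\;ds\Bigr)
$$
is an Albanese sum of length $m$.
\end{lemma}

\begin{proof}
The fiber of $\Lambda'$ over $(s,b)$ defines a zero-cycle $Z_{s,b}$ of
degree $m$ on $\cH_b$. Let $\sigma(s,b)\in\cP_b$ be the sum of the
cycle $Z_{s,b}-Z_{0,b}$ in the group law. The map $\sigma$ is
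continuous. It is holomorphic outside the proper analytic subset where
one of the two fibers of $\Lambda'$ is not reduced, hence it is
holomorphic everywhere. Outside the same subset Lemma \ref{flow} gives
$\pa_s\sigma=\iota(d_b\Tr\ell)$, so this identity holds everywhere. It
remains to integrate it, using $\sigma(0,b)=0$.
\end{proof}

\begin{lemma} \label{limit}
A locally uniform limit of Albanese sums of a fixed length $m$ is
algebraic. In particular, Albanese sums are algebraic.
\end{lemma}

\begin{proof}
Let $\sigma_k\to\sigma$ be such a sequence. Embed $\cP$ in
$\cB^\circ\times\PP^N$. By the identity theorem we may shrink $O$. So
we may assume that $\sigma$ and all $\sigma_k$ with large $k$ take
values in one standard affine chart of $\PP^N$. Let $y$ be one of the
coordinates of this chart.

For $(E,E')\in R\times R$, consider all points of the form \eqref{alb}
that lie in the chart, with $b\in\cB^\circ$ arbitrary, and project them
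to $\cB\times\C$ by $(b,y)$. The resulting sets are the fibers of a
constructible subset of $R\times R\times\cB\times\C$. Each of them has
finite fibers over $\cB$, so its dimension is at most $n$. By
noetherian induction on $R\times R$, each lies in a hypersurface of
$\cB\times\C$ whose degree is bounded independently of $(E,E')$.

Hence there are polynomials $Q_k$ of bounded degree and of norm one
with $Q_k(b,y(\sigma_k(b)))=0$. A subsequence converges to a polynomial
$Q\neq0$ with $Q(b,y(\sigma(b)))=0$. So all coordinates of $\sigma$ are
algebraic over $\C(\cB)$.
\end{proof}

\subsection{Rigidity}

The next statement is what distinguishes simple groups from $GL_1$. We
postpone its proof to Section \ref{pfmono}.

\begin{proposition} \label{mono}
No non-zero vector of $H_1(\cP_b,\Q)$ has a finite orbit under
$\pi_1(\cB^\circ,b)$.
\end{proposition}

We combine it with the Lang--N\'eron theorem \cite{LN}: if an abelian
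variety over a finitely generated extension $F$ of $\C$ receives no
non-zero homomorphism from an abelian variety defined over $\C$, then
its group of $F$-points is finitely generated.

\begin{proposition} \label{rigid}
Let $V$ be a connected variety with an \'etale map to $\cB^\circ$, and
let $\la$ be a holomorphic function on $\DD\times V$ with
$\Eu\la=\la$. Suppose that for each $s$ in a neighborhood of $0$ the
section
$$
\sigma_s=\exp\iota\Bigl(d_b\int_0^s\la\;ds\Bigr)
$$
of the pull-back $\cP_V$ is algebraic over some ball in $V$. Then
$\la=0$.
\end{proposition}

\begin{proof}
For such $s$, the image of $\sigma_s$ is a closed connected submanifold
of $\cP_V$ of dimension $n$. By the identity theorem it lies in an
algebraic subvariety of dimension $n$, so it is an irreducible
component of that subvariety. Thus $\sigma_s\in\cP(\C(V))$.

For any dense Zariski open $V'\subset V$, the image of $\pi_1(V')$ has
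finite index in $\pi_1(\cB^\circ)$. So by Proposition \ref{mono} the
Lang--N\'eron theorem applies, and $\cP(\C(V))$ is countable. For
$v\in V$, the holomorphic map $s\mapsto\sigma_s(v)$ takes only
countably many values near $0$, so it is constant. Differentiating it,
we get $d_b\la=0$. Hence $\la=\Eu\la=0$.
\end{proof}

\begin{proposition} \label{split}
Let $f$ be a holomorphic family over a disc $\DD$. Suppose that for
every $b\in\cB^\circ$ the polynomial $\chi_f(s,b;z)$ is a product of
factors $z-\alpha(s)$ with $\alpha$ holomorphic on $\DD$. Then $df=0$.
\end{proposition}

\begin{proof}
Let $\nu$ be the largest number of distinct roots of
$\chi_f(s,b;\cdot)$ for $(s,b)\in\DD\times\cB$. It is attained on an
open set. On that set the distinct roots are locally given by
holomorphic functions, and their multiplicities are locally constant.
It suffices to prove that $df=0$ on a smaller disc, so we may assume
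that the Zariski open set $\cB'\subset\cB^\circ$ on which
$\chi_f(0,b;\cdot)$ has $\nu$ distinct roots is non-empty.

Let $V$ be a connected component of the finite \'etale cover
$$
\{(b,z): b\in\cB',\ \chi_f(0,b;z)=0\}
$$
of $\cB'$, taken with its reduced structure. For $v=(b,z)\in V$, there
is by assumption a root $\la(s,v)$ of $\chi_f(s,b;\cdot)$ that is
holomorphic on $\DD$ and equals $z$ at $s=0$. It is unique by the
choice of $\nu$. The function $\la$ is locally bounded on
$\DD\times V$, and it is holomorphic near $\{0\}\times V$. So its
Taylor coefficients in $s$ are holomorphic on $V$, and the Cauchy
estimates show that $\la$ is holomorphic on $\DD\times V$. It satisfies
\eqref{euler}.

Identify a small ball in $V$ with a ball $O\subset\cB^\circ$, and let
$\DD'$ be a small disc around $0$. Over $\DD'\times O$ the distinct
roots stay apart, so $\Lambda'=\{\ell=\la\}$ is open and closed in
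$\Lambda|_{\DD'\times O}$. If $m$ is its degree, then $\Tr\ell=m\la$.
By Lemmas \ref{trace} and \ref{limit}, Proposition \ref{rigid} applies
to $m\la$. Hence $\la=0$.

This holds for every component $V$. So $\chi_f=z^\mu$, and $df=0$ by
\eqref{normchi}.
\end{proof}

\section{General case} \label{general}

\subsection{Proof of Theorem \ref{schwarz}} \label{pfschwarz}

Suppose that there are families $f_k$ over the unit disc with
$\norm{f_k'(0)}_H\to\infty$. Let $s_k$ be a point at which the
continuous function $(\frac12-|s|)\norm{f_k'(s)}_H$ attains its maximum
on $|s|\leq\frac12$. Put
$$
a_k=\norm{f_k'(s_k)}_H, \qquad
\rho_k=\tfrac12\bigl(\tfrac12-|s_k|\bigr)a_k .
$$
Then $\rho_k\to\infty$. Replacing $f_k(s)$ by $f_k(s_k+s/a_k)$, we
obtain families over the discs $|s|<\rho_k$ such that
\begin{equation} \label{brody}
\norm{f_k'(0)}_H=1, \qquad \norm{f_k'(s)}_H\leq 2 .
\end{equation}

The bundles $f_k(s)$ may leave every compact subset of $\cU$, so we
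take the limit of the spectral polynomials instead. By \eqref{normchi}
and \eqref{brody}, the maps $s\mapsto\chi_{f_k}(s,\cdot\,;\cdot)$ are
uniformly bounded holomorphic maps to a finite-dimensional space. After
passing to a subsequence, they converge locally uniformly on $\C$. By
Liouville's theorem the limit is a polynomial $\chi_\infty(b;z)$ that
does not depend on $s$. It satisfies \eqref{homog}, and
$\chi_\infty\neq z^\mu$ by the first equality in \eqref{brody}.

Choose a ball $O$ with $\ol O\subset\cB^\circ$ such that near $\ol O$
the distinct roots of $\chi_\infty$ are holomorphic functions whose
values are pairwise distinct at every point. Let $\la$ be one of them
that is not identically zero, and let $m$ be its multiplicity. Since
$\la$ is an algebraic function, it extends to a regular function on a
connected variety $V$ that is \'etale over $\cB^\circ$ and contains a
copy of $O$. It satisfies \eqref{euler}. Choose $\epsilon>0$ such that
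on $\ol O$ all the other roots are at distance more than $2\epsilon$
from $\la$.

Let $\DD$ be the unit disc, and let $\Lambda_k$, $\ell_k$ be the
objects attached to $f_k|_\DD$. For large $k$ and all
$(s,b)\in\DD\times O$, the polynomial $\chi_{f_k}(s,b;\cdot)$ has
exactly $m$ roots in the disc $|z-\la(b)|<\epsilon$, counted with
multiplicity, and none on its boundary. Therefore
$$
\Lambda_k':=\{|\ell_k-\la|<\epsilon\}\subset\Lambda_k|_{\DD\times O}
$$
is open and closed, of degree $m$. The traces $\Tr\ell_k$ on
$\Lambda_k'$ converge uniformly to $m\la$. Hence their derivatives in
$b$ converge locally uniformly, and for every $s\in\DD$
$$
\exp\iota\Bigl(d_b\int_0^s\Tr\ell_k\;ds\Bigr)\longrightarrow
\exp\bigl(sm\,\iota(d\la)\bigr)
$$
locally uniformly on $O$. By Lemma \ref{trace}, the sections on the
left are Albanese sums of length $m$. By Lemma \ref{limit}, the section
on the right is algebraic. Proposition \ref{rigid}, applied to $m\la$,
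gives $\la=0$. This is a contradiction.\qed

\subsection{Proof of Corollary \ref{cons}} \label{pfcons}

In this subsection $M$ is either the moduli space of semistable
$G$-bundles for any connected simple $G$, or the space $M(r,L)$. In the
second case $\ad E$ is the bundle of traceless endomorphisms. In both
cases $M$ is a good quotient: the regular functions on an affine open
set $M'\subset M$ are exactly the regular functions on the smooth stack
of semistable bundles lying over $M'$.

\begin{lemma} \label{compare}
There is a constant $A$ such that $\norm{\xi}_M\leq A\norm{\xi}_H$ for
all very stable $E$ and all $\xi\in T_E$.
\end{lemma}

\begin{proof}
Let $\psi$ be a regular function on $M'$. The differential of its
pull-back is a section of the cotangent stack over $M'$, that is, a
Higgs field $d\psi(E)$ depending algebraically on the semistable bundle
$E$. The composition $h(d\psi)$ descends to a regular map $M'\to\cB$,
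so it is bounded on compact subsets of $M'$. By homogeneity,
$$
|\langle d\psi(E),\xi\rangle|\leq |h_E(d\psi(E))|\cdot\norm{\xi}_H
$$
for very stable $E$. Now cover $M$ by finitely many compact subsets of
the standard affine charts, and let $\psi$ run over the coordinates.
\end{proof}

Part (1) of the corollary follows from this lemma and Theorem
\ref{schwarz}. If $S$ is covered by the disc, part (1) says that
$\norm{df_M}_M$ is bounded by a constant multiple of the hyperbolic
metric of $S$. A small neighborhood of a puncture has finite hyperbolic
area, and a holomorphic map of finite area from a punctured disc to a
projective space extends across the puncture. This proves (2).

In the situation of (3), if $2q-2+|\Sigma|>0$, then the hyperbolic area
of $S$ equals $2\pi(2q-2+|\Sigma|)$. This bounds the area, and hence
the degree, of $f_M$. Otherwise every tangent vector to $S$ is the
velocity of a holomorphic map $\C\to S$. Applying Theorem \ref{schwarz}
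to discs of growing radius, we get $df=0$.\qed

\subsection{Proof of Theorem \ref{gentype}} \label{pfgentype}

Let $f:Y\to\cU$ be a family of maximal variation, with $k=\dim Y>0$.
Let $\ol Y$ be a smooth projective compactification of $Y$ whose
boundary $D$ is a simple normal crossing divisor. For $b\in\cB^\circ$,
the scheme
$$
Y_b:=\{(y,\phi): \phi\in T^*_{f(y)},\ h_{f(y)}(\phi)=b\}
$$
is finite and flat over $Y$. A geometric point of $Y_b$ over the
generic point of $Y$ defines a one-form
$$
\langle\phi,df\rangle\in\Omega^1_{\C(Y)}\otimes_{\C(Y)}\ol{\C(Y)} .
$$
Let $\cS$ be the $\C$-span of these forms for all $b\in\cB^\circ$. It
is stable under the Galois group. It spans the right hand side over
$\ol{\C(Y)}$. Indeed, at a point $y$ where $df$ is injective, the
covectors $\langle\phi,df\rangle$ with $h_{f(y)}(\phi)\in\cB^\circ$
span $T_y^*Y$, and every irreducible component of $Y_b$ dominates $Y$.

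Any finite subset of $\cS$ is defined over a finite Galois extension
$F$ of $\C(Y)$ such that each of its elements $\alpha$ has the
following two properties.
\begin{enumerate}
\item[(a)] On the normalization of $Y$ in $F$, the form $\alpha$ is a
regular section of the pull-back of the vector bundle $\Omega^1_Y$.
\item[(b)] The form $\alpha$ is regular on every smooth projective
model of $F$.
\end{enumerate}
It suffices to check this for the generators of $\cS$. Property (a)
holds because $Y_b$ is finite over $Y$. Property (b) holds because
$\langle\phi,df\rangle$ is the pull-back of $\theta$ under a rational
map to the smooth projective variety $\cH_b$.

\begin{lemma} \label{pluri}
The variety $Y$ has a non-zero logarithmic pluricanonical form.
Moreover, let $Z\subset Y$ be a prime divisor, and suppose that an
inertia group over $Z$ acts non-trivially on $\cS$. Then there is such
a form that vanishes on $Z$.
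\end{lemma}

\begin{proof}
Take $\alpha_1,\dots,\alpha_k\in\cS$ with
$\alpha_1\wedge\dots\wedge\alpha_k\neq0$, and let $F$ be as above. The
product of the Galois conjugates of this form is a non-zero rational
pluricanonical form $\eta$ on $Y$. At the generic point of a prime
divisor of $\ol Y$, write
$\alpha_1\wedge\dots\wedge\alpha_k=a\,\eta_0$, where $\eta_0$ generates
$K_{\ol Y}(D)$ and $a\in F$. Let $w$ be a valuation of $F$ over this
divisor. If the divisor meets $Y$, then $w(a)\geq0$ by (a). If it lies
in $D$, then the pull-back of $\eta_0$ has a simple pole along $w$, and
$w(a)\geq0$ by (b). So $\eta$ is a section of a power of
$K_{\ol Y}(D)$.

Now let $\tau$ belong to the inertia group of a valuation $w$ over $Z$,
and let $\tau\alpha\neq\alpha$ for some $\alpha\in\cS$. Choose the
$\alpha_i$ so that $\alpha_1=\tau\alpha-\alpha$. By (a), the
coefficients of $\alpha$ in a local basis of $\Omega^1_Y$ are regular
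at $w$. Since $\tau$ acts trivially on the residue field, those of
$\alpha_1$ vanish at $w$. Hence $w(a)>0$, and $\eta$ vanishes on $Z$.
\end{proof}

Thus the logarithmic Kodaira dimension $\ol\kappa(Y)$ is non-negative.
Suppose that $\ol\kappa(Y)<k$. By Iitaka's fibration theorem
(\cite{Ii}, Ch.~11), some smooth variety with a proper birational map
to $Y$ has a fibration whose very general fiber is connected, has
positive dimension, and has $\ol\kappa=0$. The pull-back of $f$ to such
a fiber still has maximal variation. So we may assume that
$\ol\kappa(Y)=0$.

Then any two non-zero logarithmic pluricanonical forms have
proportional powers, so they have the same zero set. Let
$Y^\circ\subset Y$ be its complement. By Lemma \ref{pluri} and the
purity of the branch locus, each $\alpha\in\cS$ is defined on a finite
\'etale cover of $Y^\circ$. It is regular there by (a). Choose a
holomorphic disc in $Y^\circ$ along which $df\neq0$. For each
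$b\in\cB^\circ$, the roots of the spectral polynomial along this disc
are the values on $\pa_s$ of branches of elements of $\cS$. So they are
holomorphic on the whole disc. This contradicts Proposition
\ref{split}.\qed

\subsection{Proof of Proposition \ref{mono}} \label{pfmono}

We first control the local monodromy.

\begin{lemma} \label{nodal}
Outside a closed subset of $\cB$ of codimension at least two, the
cameral curves have at most nodes.
\end{lemma}

\begin{proof}
In a local coordinate $x$ on $X$, the section $b$ is a map to $\ft/W$.
Stratify $\ft/W$ by the rank $e$ of the stabilizer in $W$; the stratum
of rank $e$ has codimension $e$. Let $\Delta$ be the reduced equation
of the branch divisor of $\ft\to\ft/W$. Call a $2$-jet of a map to
$\ft/W$ \emph{bad} if it is based at a point with $e\geq3$, or if
$\Delta$ vanishes to order at least three along it. We claim that the
bad jets have codimension at least three, and that $\wt X_b$ has at
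most nodes over the points where the jet of $b$ is not bad.

For $e=0$ the curve is smooth. For $e=1$ it is locally given by
$t^2=\beta(x)$, where $\beta$ equals $\Delta\circ b$ up to a unit. Both
claims are clear in this case. For $e=2$ the stabilizer is a dihedral
group of order $2p$, $p\geq2$, with invariants
$$
q_1=t_1t_2, \qquad q_2=\tfrac12(t_1^p+t_2^p),
$$
and $\Delta$ equals $q_2^2-q_1^p$ up to a unit. The cameral curve is
given by $q_i(t)=\beta_i(x)$, where $\beta_i=\gamma_ix+O(x^2)$. The jet
is not bad exactly when $\gamma_2^2\neq\gamma_1^2$ for $p=2$, and when
$\gamma_2\neq0$ for $p>2$. So the bad jets over this stratum have
codimension three. If the jet is not bad, elimination of $x$ gives the
plane curve
$$
\gamma_2q_1-\gamma_1q_2+O(|t|^4)=0,
$$
whose quadratic part is non-degenerate. This proves the claim.

The space $H^0(X,K^d)$ surjects onto the $2$-jets at $x$ if
$H^1(X,K^d(-3x))=0$. For $d\geq2$ this fails only if $g=d=2$ and $x$ is
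a Weierstrass point, and then the cokernel has dimension one. Since $G$
is simple, only one $d_i$ equals $2$. Hence the $b$ with a bad jet at
$x$ have codimension at least three in $\cB$ for all but finitely many
$x$, and at least two for the remaining $x$. Taking the union over $x$
proves the lemma.
\end{proof}

The group $\pi_1(\cB^\circ)$ is generated by the conjugates of small
loops around general points of the divisorial components of
$\cB\setminus\cB^\circ$. The cameral curves form a flat proper family
over $\cB$. By Lemma \ref{nodal} and the Picard--Lefschetz formula,
these loops act unipotently on $H^1(\wt X_b,\Q)$, and hence on
$H_1(\cP_b,\Q)$. If a power of a unipotent operator fixes a vector,
then so does the operator. So a vector with a finite orbit is
invariant.

Let $\mathcal C$ be the total space of the family of cameral curves
over $\cB$. The line bundles $K^{d_i}$ are globally generated, so
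$\mathcal C$ is a bundle of affine spaces over the total space of
$\ft\otimes K$. Hence it is smooth, and
$H^1(\mathcal C,\Q)=H^1(X,\Q)$. By the global invariant cycle theorem
(\cite{De}, Th\'eor\`eme 4.1.1), every monodromy invariant class in
$H^1(\wt X_b,\Q)$ is the restriction of a class on a smooth
compactification of $\mathcal C$. So it is pulled back from $X$, and
$W$ fixes it. Since $\ft^W=0$, Theorem \ref{hitchin}(3) shows that
$H_1(\cP_b,\Q)$ has no non-zero invariants.\qed

\section{The case of $PGL_r$} \label{PGL}

Let $G=PGL_r$. Part (1) of Theorem \ref{vect} follows from Theorem
\ref{schwarz} and Lemma \ref{compare}. Part (2) follows from Theorem
\ref{gentype}, applied to a resolution of the subvariety. For part (3)
we need two more facts about the Hitchin fibers.

\subsection{The very general Hitchin fiber}

The monodromy of the Hitchin fibration in type $A$ was determined by
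Baraglia \cite{Ba}. We need only the following known consequence, and
we include the usual Picard--Lefschetz argument.

\begin{lemma} \label{simple}
For very general $b$, the abelian variety $\cP_b$ is simple.
\end{lemma}

\begin{proof}
It suffices to show that $H_1(\cP_b,\Q)$ is irreducible under every
subgroup of finite index in $\pi_1(\cB^\circ)$. The variety $\cP_b$ is
isogenous to the Prym variety over $X$ of the spectral curve
$$
t^r+b_2t^{r-2}+\dots+b_r=0
$$
in the total space of $K$ \cite{Hi,BNR}.

Suppose first that $(r,g)\neq(2,2)$. Then the singular spectral curves
form an irreducible hypersurface in $\cB$, whose general member has
exactly one node (compare \cite{KP}, Sect.~1). This follows from the
biduality theorem. Indeed, for $r\geq3$ the spectral curves are
hyperplane sections for a projective embedding of the total space of
$K$, and for $r=2$ they are double covers branched along hyperplane
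sections of the bicanonical curve. So the monodromy group is generated
by transvections in vanishing cycles that form a single orbit up to
sign. By Proposition \ref{mono}, no non-zero vector is orthogonal to
all these cycles, so they span $H_1(\cP_b,\Q)$.

A subspace that is stable under a subgroup of finite index is stable
under a power of each transvection, hence under the transvection
itself. If it is non-zero, it pairs non-trivially with some vanishing
cycle. So it contains that cycle, and therefore all of them.

Now let $r=g=2$. Write $X$ as $y^2=p(x)$ with $\deg p=6$. For general
$b$ the Prym variety is isogenous to the Jacobian of a curve
$y^2=p(x)(x-a)(x-a')$. Moving $a$ around the other seven branch points
gives the squares of the transvections in seven cycles. These cycles
span the homology, and any two of them have intersection number
$\pm1$. The same argument applies.
\end{proof}

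Let $\cH_b^{\rm vs}\subset\cH_b$ be the open set of pairs $(E,\phi)$
with $E$ very stable.

\begin{lemma} \label{divisor}
For $b\in\cB^\circ$, the complement of $\cH_b^{\rm vs}$ in $\cH_b$
contains a prime divisor.
\end{lemma}

\begin{proof}
The projection $f:\cH_b^{\rm vs}\to\cU$ is finite and surjective, so
$df\neq0$. For each $b'\in\cB$, the coefficients $c_j(df(\cdot),b')$ of
\eqref{chi} are symmetric differentials on $\cH_b^{\rm vs}$. If the
complement had codimension at least two, they would extend to $\cH_b$,
and so they would be invariant under translations. Along a small disc
$s\mapsto p+\exp(sv)$ in $\cH_b^{\rm vs}$, the spectral polynomial
would then not depend on $s$. Proposition \ref{split} would give
$df=0$.
\end{proof}

\subsection{Proof of Theorem \ref{vect}}

It remains to prove part (3). Let $\ol S$ be the smooth
compactification of $S$. By Section \ref{pfcons}, a holomorphic map
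$S\to U(r,L)$ extends to a morphism $\ol S\to M(r,L)$ of bounded
degree. So the non-constant maps form a constructible subset of a
scheme of finite type. If this subset is infinite, it contains a smooth
connected curve $S'$. We obtain an algebraic family
$$
f:S\times S'\to\cU
$$
such that neither $\pa_sf$ nor $\pa_{s'}f$ vanishes identically, where
$s$ and $s'$ are local coordinates on the two factors. We will show
that there is no such family.

Fix a point of $S$ and a coordinate disc around it. By Theorem
\ref{schwarz}, the norm $\norm{\pa_sf}_H$ at this point is bounded
independently of $s'$. So the coefficients $c_j(\pa_sf,b)$ are bounded
regular functions on $S'$, and hence they are constant. Thus
\begin{equation} \label{indep}
\chi(\pa_sf,b;z)\quad\text{does not depend on } s'.
\end{equation}

Let $\Lambda$ be the total space of the pull-back under $f$ of the
cotangent bundle of $\cU$. Put $\ell=\langle\phi,\pa_sf\rangle$ and
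$\ell'=\langle\phi,\pa_{s'}f\rangle$. Choose a point of $\Lambda$,
lying over $(s_0,s_0',b)\in S\times S'\times\cB^\circ$, at which
$\Lambda\to S\times S'\times\cB$ is \'etale, both $\ell$ and $\ell'$
are non-zero, and $\cP_b$ is simple. A very general point has these
properties, by Lemma \ref{simple}. Near this point, $\ell$ does not
depend on $s'$, by \eqref{indep}. Lemma \ref{flow} and \eqref{euler}
show that
$$
\pa_su=\iota(d_b\ell)\neq0, \qquad \pa_{s'}u=\iota(d_b\ell')\neq0,
$$
and that the first of these vectors does not depend on $s'$. Keeping
$b$ fixed from now on, we get
\begin{equation} \label{sum}
u(s,s')=u(s,s_0')+\bigl(u(s_0,s')-u(s_0,s_0')\bigr).
\end{equation}

The two terms on the right are algebraic germs. They extend to
non-constant morphisms $u_1:C_1\to\cH_b$ and $u_2:C_2\to\cP_b$, where
$C_1$ and $C_2$ are smooth connected projective curves that are finite
over the compactifications of $S$ and $S'$. Put
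$$
a=u_1+u_2:C_1\times C_2\to\cH_b .
$$
Let $C_1^\circ$ and $C_2^\circ$ be the preimages of $S$ and $S'$. The
fiber of $\Lambda$ over $b$ is finite over $S\times S'$, so its image
in $S\times S'\times\cH_b$ is closed. By \eqref{sum}, this image
contains the image of a non-empty analytic open subset of
$C_1^\circ\times C_2^\circ$, and hence that of the whole surface.
Therefore
$$
a(C_1^\circ\times C_2^\circ)\subset\cH_b^{\rm vs}.
$$

Let $D\subset\cH_b$ be the divisor given by Lemma \ref{divisor}. Then
$a^*D$ is a sum of fibers of the two projections of $C_1\times C_2$. So
its class vanishes on $\gamma_1\times\gamma_2$ for all
$\gamma_i\in H_1(C_i,\Q)$. In other words, the images of
$H_1(C_1,\Q)$ and $H_1(C_2,\Q)$ in $H_1(\cP_b,\Q)$ are orthogonal for
the alternating form $c_1(D)$. Since $\cP_b$ is simple and $u_1$, $u_2$
are not constant, both images are the whole space. Hence $c_1(D)=0$.
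This is impossible for a non-zero effective divisor on a projective
variety, and Theorem \ref{vect} is proved.\qed

\end{document}
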